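\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\ptl}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\les}{\lesssim}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\DD}{\mathcal D}
\newcommand{\BB}{\mathcal B}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\FF}{\mathcal F}
\newcommand{\Vb}{\underline V}
\newcommand{\Ch}{\hat\Gamma}
\newcommand{\bfa}{\mathbf a}
\newcommand{\bfb}{\mathbf b}

\begin{document}

\title[Equivariant Einstein-wave maps with angular momentum]{Global Regularity and Scattering for Large Data of the 2+1 Dimensional Equivariant Einstein-Wave Map System with Angular Momentum}
\author{Claude}
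\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the 2+1 equivariant Einstein-wave map system without assuming that the rotations are hypersurface orthogonal. The target is any Cartan-Hadamard manifold of bounded curvature, with any isometric circle action. We prove that every smooth, asymptotically flat solution with compactly supported data is geodesically complete, decays like a free wave, scatters, and radiates all of its mass and angular momentum. There is no smallness assumption. In particular, rotating equivariant vacuum and electrovacuum spacetimes with a translational Killing field are complete.
\end{abstract}
\maketitle

\section{Background and Introduction}

Let $(N,h)$ be a complete, simply connected Riemannian manifold with sectional curvatures in a bounded interval $[-\kappa^2,0]$. Let $\mathbb R/2\pi\mathbb Z$ act on $N$ by isometries, with generator $K$. The action is arbitrary and may be trivial. The Einstein-wave map system for a $2+1$ dimensional spacetime $(M,g)$ and a map $U:M\to N$ is
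\begin{equation}\label{ewm}
\operatorname{Ric}(g)=U^*h,\qquad \operatorname{tr}_g\nabla dU=0 .
\end{equation}
The first equation is equivalent to $\mathbf E_{\mu\nu}=\mathbf T_{\mu\nu}$. A solution is \emph{equivariant} if the circle acts on $(M,g)$ by rotations about a timelike axis $\Gamma$ and $\ptl_\theta U=K(U)$. In null coordinates $\xi=T+R$, $\eta=T-R$ on the space of orbits,
\begin{equation}\label{metric}
g=-\Omega^2d\xi\,d\eta+r^2(d\theta+A)^2,\qquad \Omega=e^Z,\qquad U=e^{i\theta}\cdot u(\xi,\eta).
\end{equation}
The 1-form $A$ describes the dragging of inertial frames. It is closed exactly when $\ptl_\theta$ is hypersurface orthogonal, and we do not assume this.

For a vector field $X$ along $u$, put
\[
D_\mu u=\ptl_\mu u-A_\mu K,\qquad D_\mu X=\nabla_\mu X-A_\mu\nabla_XK .
\]
The connection $D$ preserves $h$. It is covariant under the changes of gauge $\theta\to\theta-\chi$, $A\to A+d\chi$, $u\to e^{i\chi}\cdot u$. If $X$ is an invariant vector field on $N$, then $D_\mu(X\circ u)=\nabla_{D_\mu u}X$. Define the angular momentum $J$ and the potentials $W,P$ by
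\[
dA=\frac{\Omega^2J}{r^3}\,d\xi\wedge d\eta,\qquad W=\frac12|K|^2,\qquad P=\frac{|K|^2}{r}+\frac{2J^2}{r^3}.
\]

\begin{proposition}\label{p:eq}
Let $V=r^{1/2}D_\xi u$ and $\Vb=r^{1/2}D_\eta u$. An equivariant solution of \eqref{ewm} satisfies
\begin{gather}
\ptl_\xi(\Omega^{-2}r_\xi)=-\Omega^{-2}|V|^2,\quad \ptl_\eta(\Omega^{-2}r_\eta)=-\Omega^{-2}|\Vb|^2,\quad r_{\xi\eta}=\tfrac14\Omega^2P,\label{eq:r}\\
J_\xi=-r\ip K{D_\xi u},\qquad J_\eta=r\ip K{D_\eta u},\label{eq:J}\\
Z_{\xi\eta}=-\frac12\ip{D_\xi u}{D_\eta u}-\frac{\Omega^2}8\Big(\frac{|K|^2}{r^2}+\frac{6J^2}{r^4}\Big),\label{eq:Z}\\
D_\eta V=-\frac{r_\xi}{2r}\Vb+E_+,\qquad D_\xi\Vb=-\frac{r_\eta}{2r}V+E_-,\label{eq:V}
\end{gather}
where $E_\pm=\Omega^2r^{-3/2}\big(-\frac14\nabla W\pm\frac{J}{2r}K\big)$.
\end{proposition}

\begin{proof}
Let $\check g=-\Omega^2d\xi\,d\eta$ and $e=r^{-1}\ptl_\theta$, and lift $\ptl_\xi,\ptl_\eta$ orthogonally to $e$. The Kaluza-Klein formulas for \eqref{metric} give the horizontal Ricci tensor
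\[
\operatorname{Ric}(\check g)-r^{-1}\check\nabla^2r+2J^2r^{-4}\check g
\]
and the remaining components
\[
\operatorname{Ric}(e,e)=-\frac{\square_{\check g}r}{r}-\frac{2J^2}{r^4},\qquad \operatorname{Ric}(\ptl_\xi,e)=-\frac{J_\xi}{r^2},\qquad \operatorname{Ric}(\ptl_\eta,e)=\frac{J_\eta}{r^2}.
\]
Equating these with $U^*h$ gives \eqref{eq:r}--\eqref{eq:Z}. The wave map equation is
\[
D_\eta(rD_\xi u)+D_\xi(rD_\eta u)=-\frac{\Omega^2}{2r}\nabla W.
\]
Since $K$ is a Killing field, $\nabla_X\nabla K=\operatorname{Rm}^N(X,K)$, and a direct computation gives
\begin{equation}\label{comm}
\begin{aligned}
D_\xi D_\eta u-D_\eta D_\xi u&=-\Omega^2Jr^{-3}K,\\
[D_\xi,D_\eta]X&=\operatorname{Rm}^N(D_\xi u,D_\eta u)X-\Omega^2Jr^{-3}\nabla_XK.
\end{aligned}
\end{equation}
The first identity turns the wave map equation into \eqref{eq:V}.
\end{proof}

We measure mass by the function $\beta$ defined by
\[
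e^{-2\beta}=g(\nabla r,\nabla r)=-4\Omega^{-2}r_\xi r_\eta.
\]
The mass used in \cite{AGS,DG} is $1-e^{-2\beta}$. The model at spatial infinity is the flat spinning cone \cite{DJH},
\begin{equation}\label{cone}
-\mu\,dt^2+\frac{dr^2}{\mu}+r^2\Big(d\theta-\frac{J_\infty}{r^2}dt\Big)^2,\qquad \mu=e^{-2\beta_\infty}+\frac{J_\infty^2}{r^2}.
\end{equation}
Its deficit angle is $2\pi(1-e^{-\beta_\infty})$.

\begin{definition}
\emph{Admissible data} are smooth equivariant Cauchy data for \eqref{ewm} on $\Sigma_0=\mathbb R^2$ which satisfy the constraint equations and which, outside a compact set, agree with the data induced on $\{t=0,\ r\text{ large}\}$ by a metric \eqref{cone} and a constant map $U\equiv p$.
\end{definition}

The point $p$ is necessarily fixed by the action. Admissible data of any size are easy to construct. Choose profiles $u(r)$ and $\Pi(r)\in T_{u(r)}N$ which equal $p$ and $0$ outside an annulus. In the polar gauge of Section \ref{s:mor}, the constraints are the linear equations
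\[
J'=-r\ip K\Pi,\qquad \mu'=-r(|\Pi|^2+|u'|^2)\mu-P,\qquad J(0)=0,\quad\mu(0)=1,
\]
for $J$ and $\mu=e^{-2\beta}$. The data are admissible exactly when $\mu(\infty)>0$. If $K\not\equiv0$, take $\Pi=\pm K(u)$, increase the amplitude of $u$, and dilate. This produces every deficit angle in $(0,2\pi)$ together with every $J_\infty\neq0$.

By the theorem of Choquet-Bruhat and Geroch \cite{CBG}, admissible data have a unique maximal globally hyperbolic development, and it is equivariant.

The existing large data theory for a nontrivial action concerns the \emph{non-rotating} subclass. There $N$ is a surface of revolution and $u$ stays on one meridian, so that $J\equiv0$ and $u$ solves a scalar equation. For this subclass Andersson, Gudapati and Szeftel \cite{AGS}, building on \cite{diss}, proved global regularity under the Grillakis condition on the target. Dodson and Gudapati \cite{DG} proved small energy scattering for two partial linearizations of the same equations. Gudapati \cite{G22} extended this to the fully coupled non-rotating system, again for small energy, and left open the convergence of the metric to Minkowski space.

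We prove regularity and scattering with rotation, for data of any size and targets of any dimension.

\begin{theorem}[Global regularity]\label{t:reg}
The maximal development of admissible data is future and past causally geodesically complete.
\end{theorem}

\begin{theorem}[Decay and scattering]\label{t:scat}
For admissible data, the future of $\Sigma_0$ has coordinates \eqref{metric} in which the solution is the cone \eqref{cone} for $\eta\le1$, and in which the following hold for $\eta\geq1$.
\begin{enumerate}
\item The map decays at the rate of a free wave, and the metric tends to the Minkowski metric:
\begin{gather*}
d(u,p)+\xi|D_\xi u|+\eta|D_\eta u|\les(\xi\eta)^{-1/2},\\
\beta\les\eta^{-2},\qquad |J|+|Z|+\Big|\frac rR-1\Big|+R|A|\les\eta^{-1}.
\end{gather*}
\item Regard $\Phi=\exp_p^{-1}U$ as a $T_pN$-valued function on Minkowski space with polar coordinates $(T,R,\theta)$. There is a finite energy solution of $\square\Phi_\infty=0$ on $\mathbb R^{2+1}$ such that
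\[
\|\nabla_{T,x}(\Phi-\Phi_\infty)(T)\|_{L^2(\mathbb R^2)}\les T^{-3/4}.
\]
\item The radiation field $\FF(\eta)=\lim_{\xi\to\infty}r^{1/2}\exp_p^{-1}u$ exists and is $C^1$. It carries all of the mass and angular momentum: if $\tau$ is proper time at null infinity and $\Lambda=\nabla K(p)$, then
\[
1-e^{-\beta_\infty}=\int|\ptl_\tau\FF|^2d\tau,\qquad J_\infty=-\int\ip{\Lambda\FF}{\ptl_\tau\FF}\,d\tau .
\]
\end{enumerate}
The same statements hold in the past.
\end{theorem}

The interest of \eqref{ewm} comes from dimensional reduction \cite{Mon,Mai,BMG}. The vacuum Einstein equations in $n+3$ dimensions with $n$ commuting spacelike translations are equivalent to \eqref{ewm} with $N=SL(n+1,\mathbb R)/SO(n+1)$. For $n=1$ this is the hyperbolic plane. The $3+1$ Einstein-Maxwell equations with one translation give the complex hyperbolic plane. In each case the original metric is
\begin{equation}\label{lift}
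(\det G)^{-1}g+G_{ij}(dz^i+B^i)(dz^j+B^j).
\end{equation}
Here $G$ is a smooth positive definite matrix function of $U$, and $dB^i$ is linear in $*dU$ with coefficients that are smooth functions of $U$. All these targets satisfy our hypotheses.

\begin{corollary}\label{c:lift}
The vacuum and electrovacuum spacetimes \eqref{lift} that arise from admissible data are globally hyperbolic and causally geodesically complete. Hence, by \cite{GLS}, they are inextendible even as continuous Lorentzian manifolds.
\end{corollary}

It is conjectured that all asymptotically flat $3+1$ vacuum spacetimes with a translational Killing field are complete; see \cite{AGS}. For compactly supported data, Corollary \ref{c:lift} settles the whole equivariant case, with both polarizations excited independently. The circle acts by Ehlers transformations, so in general it is not a symmetry of \eqref{lift}. The conjecture without equivariance remains open. We also do not treat the positively curved targets or the non-compactly supported data that \cite{AGS} allows in the non-rotating case.

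The usual approach first excludes concentration of energy and then develops a small energy theory at critical regularity. We instead prove a subcritical estimate directly for large solutions (Theorem \ref{t:morrey}): for some $\eps>0$,
\begin{equation}\label{key}
\beta\les\varrho^{2\eps},\qquad\text{where}\quad\varrho=\frac1\eta-\frac1\xi=\frac{2R}{\xi\eta}.
\end{equation}
This one inequality gives a Morrey bound at the axis and decay of the mass at late times. The proof of the theorems has three steps.

First, we combine the Morawetz multiplier $r^{1-\delta}\ptl_r$ with multipliers built from convex functions on $N$. These are centred at points that move with the solution, one for each scale. The first multiplier bounds the kinetic energy by $\delta$ times the static energy, and the others give the reverse bound with constant $\delta^{-1/2}$. For small $\delta$ the estimates close, whatever the size of the solution.

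Second, the characteristic inequalities for the energy densities are invariant under the inversion $(\xi,\eta)\to(1/\xi,1/\eta)$. Timelike infinity can therefore be treated as one more point of the axis, and a hole-filling argument gives \eqref{key}.

Third, given \eqref{key}, the wave map equation becomes a linear inequality with subcritical coefficients. We integrate it with Poisson's formula.

Several ingredients come from earlier work. The monotonicity of the mass and the better behaviour of $\xi$-derivatives are used as in \cite{AGS}. Characteristic inequalities and radial multipliers for symmetric wave maps go back to Christodoulou and Tahvildar-Zadeh \cite{CTZ1,CTZ2} and to Shatah and Tahvildar-Zadeh \cite{STZ}. Convex functions and hole-filling are classical tools for harmonic maps; see \cite{GH}.

On Minkowski space, symmetric wave maps into general targets were treated by Struwe \cite{St1,St2}, and Zhou \cite{Zh} gave a physical space approach to the radial case. The large data theory without symmetry is in \cite{ST,KS}. When $K\equiv0$ the wave map decouples from gravity, which is the basis of the work of Berger, Chru\'sciel and Moncrief on cylindrical waves \cite{BCM}. Cicortas \cite{Ci} proved regularity below the mass gap for a circularly symmetric scalar field with negative cosmological constant, also by gaining a small power of $r$. Huneau \cite{Hu} proved small data stability with only the translation symmetry. Rotating translation invariant waves were studied perturbatively in \cite{BKL}, and a rotating complex scalar field was studied numerically in \cite{JG}.

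\subsection*{Notation}
Constants in $\les$ and $\approx$ depend only on the target and the data. Outgoing rays are the curves $\eta=\mathrm{const}$, and ingoing rays are the curves $\xi=\mathrm{const}$. We write
\[
f=O_1(\omega)\quad\text{if}\quad |f|+R|\ptl_\xi f|\les\omega .
\]
Such bounds can be multiplied.

\section{Decay of the Mass}

\subsection{The Target and the Coordinates}

Let $N_0$ be the fixed point set of the action. It is a closed, convex, totally geodesic submanifold. The nearest point projection $\pi_0:N\to N_0$ is smooth, invariant and 1-Lipschitz. Put $f_q=\frac12d(\cdot,q)^2$.

\begin{lemma}\label{l:target}
\begin{enumerate}
\item We have $d(\cdot,N_0)\le\pi|K|$. Within a bounded distance of $N_0$, $|\nabla K|\les1$ and $|\nabla W|\les|K|\les d(\cdot,N_0)$.
\item We have $h\le\nabla^2f_q\le(1+\kappa\,d(\cdot,q))h$, and $\nabla f_q$ is 1-Lipschitz in $q$.
\item If $q\in N_0$, then $f_q$ is invariant and $\ip{\nabla W}{\nabla f_q}\ge|K|^2$.
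\end{enumerate}
\end{lemma}

\begin{proof}
An orbit has diameter at most $\pi|K|$, and its circumcentre is a fixed point. The identity $\nabla_X\nabla K=\operatorname{Rm}^N(X,K)$ shows that $|\nabla K|$ is constant on $N_0$. Along geodesics leaving $N_0$ it is a linear equation for $(K,\nabla K)$ with bounded coefficients. Since $\nabla W=-\nabla_KK$, this proves (1). Part (2) follows from the comparison theorems, because $\nabla f_q(x)=-\exp_x^{-1}q$. For (3), expand $K(Kf_q)=0$ to get $\ip{\nabla W}{\nabla f_q}=\nabla^2f_q(K,K)$.
\end{proof}

Let $R$ be the distance from the centre on $\Sigma_0$. Choose $T_0>2$ so that the data are those of \eqref{cone} for $R\ge T_0-2$. Set $\xi=T_0+R$ and $\eta=T_0-R$ on $\Sigma_0$, and extend them as null coordinates. The ray $\eta=1$ lies in the exact cone. Reparametrize $\xi$ for $\xi\ge2T_0$ so that $r_\xi=\frac12$ on this ray for all large $\xi$. Finally, label the outgoing rays from the axis by requiring $\eta=\xi$ on $\Gamma$.

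In a smooth gauge, $r,Z,A,u$ are smooth functions of $(T,R)$ up to the axis, with $r$ odd and $Z$ even in $R$. Near the axis, $K(u)=O(R)$, $J=O(R^3)$ and $\beta=O(R^2)$.

Let $\DD$ be the part $\eta\ge1$ of the orbit space of the future development. It is a relatively open past subset of $\{T\ge T_0,\ 1\le\eta\le\xi\}$. Its past boundary $\BB$ consists of a compact segment of $\Sigma_0$ and the ray $\eta=1$. On that ray $u=p$ and $J=J_\infty$, and $Z_\xi=0$ for large $\xi$ by \eqref{eq:r}. Ingoing rays in $\DD$ begin on $\BB$. Outgoing rays begin on $\Gamma$ or on the segment of $\Sigma_0$. Let $\eta_*\in(T_0,\infty]$ be the supremum of $\eta$ on $\Gamma$.

\subsection{Basic Estimates}

Define
\[
a=(|V|^2+P)^{1/2},\qquad b=(|\Vb|^2+P)^{1/2}.
\]

\begin{lemma}\label{l:basic}
In $\DD$ we have $0\le\beta\le\beta_\infty$, and
\begin{gather}
r_\xi\approx-r_\eta\approx\Omega\approx1,\quad r\approx R,\quad |K|^2+d(u,N_0)^2+|J|/r\les\beta,\label{b1}\\
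\beta_\xi\approx a^2,\qquad-\beta_\eta\approx b^2,\qquad |\ptl_\eta a|\les\frac bR,\qquad|\ptl_\xi b|\les\frac aR.\label{b2}
\end{gather}
Moreover, $\DD=\{T\ge T_0,\ 1\le\eta\le\xi,\ \eta<\eta_*\}$.
\end{lemma}

\begin{proof}
By \eqref{eq:r}, the function $\mu=-4\Omega^{-2}r_\xi r_\eta$ satisfies
\[
\mu_\xi=4\Omega^{-2}r_\eta|V|^2-r_\xi P,\qquad\mu_\eta=4\Omega^{-2}r_\xi|\Vb|^2-r_\eta P.
\]
Call a curve inward if $\xi$ is nonincreasing and $\eta$ is nondecreasing along it. As long as $r_\xi>0>r_\eta$, the function $\mu$ is nondecreasing along inward curves. Every point is reached from the far exterior by such a curve, following $\Sigma_0$ and then an ingoing ray. So the signs persist and $\mu\ge e^{-2\beta_\infty}$. From every point an inward curve leads to $\Gamma$, following an outgoing ray to the past and then possibly $\Sigma_0$. Since $\mu=1$ on $\Gamma$, we get $\mu\le1$. We can now write
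\begin{equation}\label{eq:beta}
2\beta_\xi=\frac{|V|^2}{r_\xi}+e^{2\beta}r_\xi P,\qquad2\beta_\eta=\frac{|\Vb|^2}{r_\eta}+e^{2\beta}r_\eta P.
\end{equation}

By \eqref{eq:r}, $|\ptl_\eta\log r_\xi|=e^{2\beta}|r_\eta|P\le2|\beta_\eta|$, and likewise $|\ptl_\xi\log(-r_\eta)|\le2\beta_\xi$. Integrating the first inequality from $\BB$ gives $r_\xi\approx1$. Since $r_\eta=-r_\xi$ on $\Gamma$, the second gives $-r_\eta\approx1$. The bounds for $\Omega$, $r$, $\beta_\xi$ and $\beta_\eta$ follow.

By \eqref{eq:beta}, $|K||D_\xi u|\le\beta_\xi$ and $|K||D_\eta u|\le-\beta_\eta$. Integrate along an inward curve to $\Gamma$, using Lemma \ref{l:target} and \eqref{eq:J}. This gives $d(u,N_0)^2\le2\pi\beta$ and $|J|\le r\beta$, which completes \eqref{b1}. In particular $|\nabla K|\les1$ along $u$, and
\begin{equation}\label{b3}
|E_\pm|\les R^{-3/2}|K|.
\end{equation}
Now $a$ is the length of the vector $(|V|,\,r^{-1/2}|K|,\,\sqrt2\,r^{-3/2}J)$. By \eqref{eq:V} and \eqref{eq:J}, the $\eta$-derivative of each entry is $O(b/R)$. The estimate for $b$ is symmetric.

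The last assertion says that no first singularity occurs off the axis, and the argument is the standard one \cite{Daf,AGS}. Consider a small null rectangle to the past of such a point. There $r$ is bounded below, so \eqref{b2} and Gronwall's inequality bound $a$ and $b$. Hence $u$ stays in a compact set, and \eqref{eq:Z} bounds $dZ$. In the gauge $A_\xi=0$ the equations are a semilinear wave system in $1+1$ dimensions, coupled to transport equations for $J$ and $A_\eta$. These $C^1$ bounds allow the solution to be continued.
\end{proof}

\subsection{Morawetz Estimates}\label{s:mor}

\begin{proposition}\label{p:mor}
There is $\delta>0$ with the following property. Suppose that the triangle $\Delta=\{\eta_0\le\eta\le\xi\le\eta_0+L\}$ lies in $\DD$, and let $0<\lambda<1$. Then $\Delta$ contains a point at which
\[
R\approx\lambda L\qquad\text{and}\qquad\beta\les\lambda^\delta\sup_\Delta\beta .
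\]
The constants do not depend on $\Delta$ or $\lambda$.
\end{proposition}

\begin{proof}
Let $t$ be proper time on $\Gamma$, extended as a constant along the integral curves of
\[
e^{2\beta}\nabla r=(2r_\xi)^{-1}\ptl_\xi+(2r_\eta)^{-1}\ptl_\eta.
\]
By \eqref{b1}, $\Delta$ contains a square in the coordinates $(t,r)$, with one side on $\Gamma$ and side length comparable to $L$. The system is scale invariant, so we may take the square to be $[0,1]^2$. Put $\bar\beta=\sup_\Delta\beta$.

In the gauge $A=\omega\,dt$, the metric of the orbit space is $e^{2\beta}(-c^2dt^2+dr^2)$ with $c(t,0)=1$. Let
\[
\Pi=c^{-1}D_tu,\qquad\Psi=u_r,\qquad e=\frac r2(|\Pi|^2+|\Psi|^2),\qquad v=\frac12e^{2\beta}P.
\]
In these variables the field equations give
\begin{equation}\label{polar}
\begin{gathered}
\beta_r=e+v,\quad c_r=-2cv,\quad J_r=-r\ip K\Pi,\quad\omega_r=2ce^{2\beta}Jr^{-3},\\
D_t\Pi=\frac1rD_r(rc\Psi)-\frac{ce^{2\beta}}{r^2}\nabla W,\qquad D_t\Psi=D_r(c\Pi)+\omega_rK.
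\end{gathered}
\end{equation}
In particular $e^{-2\beta_\infty}\le c\le1$. For $0<\delta\le\frac12$ define the finite quantities
\[
\mathcal K=\iint r^{-\delta}\Big(r|\Pi|^2+\frac{J^2}{r^3}\Big)dr\,dt,\qquad
\mathcal G=\iint r^{-\delta}\Big(r|\Psi|^2+\frac{|K|^2}r\Big)dr\,dt,
\]
where the integrals are over the square. Let $\chi\ge0$ be a smooth cutoff that equals $1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. The constants in the next two estimates do not depend on $\delta$.

\smallskip\noindent\emph{First estimate.} By \eqref{polar},
\[
\ptl_t\big(r\ip\Pi\Psi\big)=\frac c2(|\Psi|^2-|\Pi|^2)+2c_re+ce_r-ce^{2\beta}\Big(\frac{\ptl_rW}r+\frac{2JJ_r}{r^3}\Big).
\]
Also $-c_rv-2\beta_rcv=c_re$, so $\ptl_r(c(e-v))=2c_re+ce_r-\frac12ce^{2\beta}P_r$. Subtracting, we obtain
\[
\ptl_t\big(r\ip\Pi\Psi\big)-\ptl_r\big(c(e-v)\big)=\frac c2(|\Psi|^2-|\Pi|^2)-ce^{2\beta}\Big(\frac W{r^2}+\frac{3J^2}{r^4}\Big).
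\]
Multiply by $r^{1-\delta}\chi(r)$ and integrate by parts. The boundary terms and the region $r\ge\frac12$ contribute $O(\bar\beta)$. Therefore
\[
\iint cr^{-\delta}\Big[\Big(1-\frac\delta2\Big)r|\Pi|^2-\frac\delta2r|\Psi|^2+e^{2\beta}\Big(\delta\frac Wr+(2+\delta)\frac{J^2}{r^3}\Big)\Big]dr\,dt=O(\bar\beta),
\]
which implies
\begin{equation}\label{mor1}
\mathcal K\les\delta\,\mathcal G+\bar\beta .
\end{equation}

\smallskip\noindent\emph{Second estimate.} Fix $0<s\le1$, and set
\[
q(t)=\pi_0(u(t,s)),\qquad X(t,r)=\nabla f_{q(t)}(u(t,r)),\qquad\chi_s(r)=\chi(r/s).
\]
For $r\le s$, Lemma \ref{l:target}, \eqref{b1} and the Cauchy-Schwarz inequality give
\begin{equation}\label{X}
|X|\le\pi|K|(t,s)+\int_r^s|\Psi|\,dr'\les\bar\beta^{1/2}\Big(1+\log\frac sr\Big)^{1/2}.
\end{equation}
Since $\pi_0$ is invariant, $|\dot q|\le|D_tu(t,s)|$. Since $f_q$ is invariant, it follows that
\[
|D_tX|\les\Big(1+\log\frac sr\Big)^{1/2}|\Pi(t,r)|+|\Pi(t,s)|.
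\]
The equation for $\Pi$ gives
\begin{multline*}
\int\chi_sc\Big(r\nabla^2f_q(\Psi,\Psi)+\frac{e^{2\beta}}r\ip{\nabla W}X\Big)dr\\
=-\frac d{dt}\int\chi_sr\ip\Pi X\,dr-\int\chi_s'\,rc\ip\Psi X\,dr+\int\chi_sr\ip\Pi{D_tX}\,dr.
\end{multline*}
The left side is bounded below by Lemma \ref{l:target}. By \eqref{X}, the integral under the time derivative is $O(s\bar\beta)$. In the term containing $\chi_s'$ we use the first inequality of \eqref{X}. Integrating in $t$, we find
\begin{multline*}
\int_0^1\!\!\int_0^{s/2}\Big(r|\Psi|^2+\frac{|K|^2}r\Big)dr\,dt\les s\bar\beta+\int_0^1\Big[|K|^2(t,s)+\int_{s/2}^sr|\Psi|^2dr\Big]dt\\
+\int_0^1\Big[s^2|\Pi(t,s)|^2+\int_0^s\Big(1+\log\frac sr\Big)^{1/2}r|\Pi|^2dr\Big]dt.
\end{multline*}
Now integrate over $0<s\le1$ against $\delta s^{-1-\delta}ds$. On the left this produces the weight $((2r)^{-\delta}-1)_+\ge\frac12r^{-\delta}-1$. The first bracket contributes $O(\delta\mathcal G)$. The second contributes $O(\delta^{-1/2}\mathcal K)$, because
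\[
\int_r^\infty\Big(1+\log\frac sr\Big)^{1/2}\delta s^{-1-\delta}ds\le(1+\delta^{-1})^{1/2}r^{-\delta}.
\]
Thus
\begin{equation}\label{mor2}
\mathcal G\les\delta\,\mathcal G+\delta^{-1/2}\mathcal K+\bar\beta .
\end{equation}

Together, \eqref{mor1} and \eqref{mor2} give $\mathcal G\les\delta^{1/2}\mathcal G+\delta^{-1/2}\bar\beta$. Fix $\delta$ small enough to absorb the first term. Then $\mathcal G+\mathcal K\les\bar\beta$, and so
\[
\int_0^1\beta(t,\lambda)\,dt\le\lambda^\delta\iint r^{-\delta}\beta_r\,dr\,dt\les\lambda^\delta\bar\beta.
\]
Some point on the line $r=\lambda$ therefore has the required properties.
\end{proof}

\subsection{A Morrey Estimate for Large Data}

Put $\bfa=\xi a$ and $\bfb=\eta b$. On $\eta=1$ we have $a=\sqrt2|J_\infty|r^{-3/2}$, so $\bfa$ is bounded on $\BB$.

\begin{theorem}\label{t:morrey}
There is $\eps\in(0,\frac14]$ such that $\beta\les\varrho^{2\eps}$ in $\DD$.
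\end{theorem}

\begin{proof}
Fix an ingoing ray $\xi=\xi_1$, and use the coordinates
\[
x=\frac1\xi-\frac1{\xi_1},\qquad z=\frac1\eta-\frac1{\xi_1}.
\]
Then $\varrho=z-x$, and \eqref{b2} keeps its form:
\begin{equation}\label{inv}
-\beta_x\approx\bfa^2,\qquad\beta_z\approx\bfb^2,\qquad|\ptl_z\bfa|\les\frac{\bfb}{z-x},\qquad|\ptl_x\bfb|\les\frac{\bfa}{z-x}.
\end{equation}
No constant below depends on $\xi_1$. The ray $x=0$ meets $\BB$ at some $z=\bar y\le1$. Along this ray define
\[
m(y)=\beta\big|_{x=0,\,z=y},\qquad S(y)=y^{1/2}\Big(1+\int_y^{\bar y}z^{-1/2}m'(z)\,dz\Big).
\]
The function $m$ is nondecreasing. We claim that
\begin{equation}\label{claim}
m(y)\les S(y).
\end{equation}

Fix $y>0$ on the ray and consider the triangle $\Delta=\{y\le x\le z\le2y\}$. Its top vertex has $\eta<\eta_*$. So it lies in $\DD$ unless its bottom vertex has $\eta<T_0$, that is, unless $1/\xi_1+2y>1/T_0$. In that case either $y\gtrsim1$, or the point $(0,y)$ is within $O(y)$ of the centre of $\Sigma_0$, where $\beta=O(R^2)$. Either way $m(y)\les y^{1/2}\le S(y)$.

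Suppose then that $\Delta\subset\DD$. All values of $\xi$ and $\eta$ in $\Delta$ are within a factor $2$ of each other, and $\sup_\Delta\beta\le m(2y)$. Proposition \ref{p:mor} gives a point $(x_0,z_0)\in\Delta$ with
\[
z_0-x_0\approx\lambda y,\qquad\beta(x_0,z_0)\le C\lambda^\delta m(2y).
\]
In the region $\mathcal E=\DD\cap\{0\le x\le x_0,\ z\ge z_0\}$ we have $z-x\gtrsim\lambda z$. If $(x,z)\in\mathcal E$, then $\mathcal E$ contains the outgoing segment from $(x,z)$ to $(0,z)$, and the ingoing segment from $\BB$ to $(x,z)$. Let
\[
B(x)=\int_{\{z\,:\,(x,z)\in\mathcal E\}}\bfb(x,z)\,\frac{dz}z.
\]
Integrating the third inequality of \eqref{inv} from $\BB$ gives $\bfa(x,z)\le C_\lambda(1+B(x))$ in $\mathcal E$. The fourth then gives
\[
B(x)\le B(0)+\frac{C_\lambda}y\int_0^x(1+B(x'))\,dx'.
\]
Since $x_0\le2y$, Gronwall's inequality shows that $\bfa\le C_\lambda(1+B(0))$ in $\mathcal E$. By the Cauchy-Schwarz inequality,
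\[
B(0)^2\les y^{-1/2}\int_y^{\bar y}z^{-1/2}m'(z)\,dz.
\]
Integrating $\beta_x$ along $z=z_0$, we conclude that
\[
m(y)\le m(z_0)\le\beta(x_0,z_0)+C_\lambda y\,(1+B(0)^2)\le C\lambda^\delta m(2y)+C_\lambda S(y).
\]
Finally, $m(2y)\le m(y)+\sqrt2S(y)$. Choosing $\lambda$ with $C\lambda^\delta\le\frac12$ proves \eqref{claim}.

By the definition of $S$ and by \eqref{claim},
\[
y\,(m+S)'=\tfrac12S\ge2\eps\,(m+S)
\]
for some $\eps\in(0,\frac14]$. Hence $y^{-2\eps}(m+S)$ is nondecreasing. At $y=\bar y$ it is $O(\bar y^{1/2-2\eps})=O(1)$. Since $y=\varrho$ on the ray, the theorem follows.
\end{proof}

\section{Global Regularity and Scattering}

\subsection{Estimates along Null Rays}

Put $\alpha=(\eta/\xi)^{1/2}\varrho^\eps\le1$. Then $\alpha R^{-1/2}\approx\xi^{-1}\varrho^{\eps-1/2}$. Define
\[
|\ptl u|_*=|D_\xi u|+\frac\eta\xi|D_\eta u|+\frac{|K|}R,\qquad Y=D_\xi V+\frac{r_\xi}rV .
\]
Note that
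\begin{equation}\label{DDu}
R\,|D_\xi D_\xi u|\les R^{1/2}|Y|+|D_\xi u|.
\end{equation}

\begin{lemma}\label{l:null}
In $\DD$ we have
\begin{gather}
R|D_\xi u|+|K|+|J|/R\les\alpha,\qquad d(u,p)\les(\eta/\xi)^{1/2},\label{n1}\\
|Z_\xi|+|r_{\xi\xi}|+|r_{\xi\eta}|+\beta_\xi\les\alpha^2/R,\label{n2}\\
|D_\eta Y|\les R^{-3/2}|\ptl u|_*,\qquad R^2|D_\xi D_\xi u|\les\alpha.\label{n3}
\end{gather}
\end{lemma}

\begin{proof}
In this proof, all integrals are along the ingoing ray from $\BB$ to the point considered. On that ray $|d\eta'|=\eta'^2|d\varrho'|$, $\varrho\le\varrho'\le1$ and $R'\ge R$. By Theorem \ref{t:morrey} and \eqref{inv}, the integral of $\bfb^2d\varrho'$ over $s\le\varrho'\le2s$ is $O(s^{2\eps})$. Summing over dyadic $s$ gives
\begin{equation}\label{dyadic}
\int\bfb\,\varrho'^{-\gamma}d\varrho'\les\varrho^{\eps+\frac12-\gamma}\quad(\gamma\ge1),\qquad\int\bfb\,\varrho'^{-1/2}d\varrho'\les1.
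\end{equation}
The case $\gamma=1$ and \eqref{inv} give $\bfa\les\varrho^{\eps-1/2}$. This says that $a\les\alpha R^{-1/2}$, which is the first part of \eqref{n1}. The second part follows from $|\ptl_\eta d(u,p)|\le|D_\eta u|$ and
\[
\int bR'^{-1/2}d\eta'\les(\eta/\xi)^{1/2}\int\bfb\,\varrho'^{-1/2}d\varrho'.
\]
In particular, $u$ takes values in a compact subset of $N$.

By \eqref{eq:Z}, $|Z_{\xi\eta}|\les ab/R$. The case $\gamma=\frac32-\eps$ of \eqref{dyadic} gives
\[
|Z_\xi|\les\xi^{-2}\Big(1+\int\bfa\bfb\,\frac{d\varrho'}{\varrho'}\Big)\les\xi^{-2}\varrho^{2\eps-1}\approx\frac{\alpha^2}R.
\]
The rest of \eqref{n2} follows from \eqref{eq:r} and \eqref{b2}.

Next differentiate \eqref{eq:V}. By the choice of $Y$, the terms in $r_\xi^2r^{-2}\Vb$ cancel, and we obtain
\[
D_\eta Y=-\frac{r_{\xi\xi}}{2r}\Vb-\frac{r_\xi}{2r}D_\xi\Vb+D_\xi E_++\frac{r_\xi}rE_++\ptl_\eta\Big(\frac{r_\xi}r\Big)V+[D_\eta,D_\xi]V.
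\]
The first term and the curvature part of the commutator \eqref{comm} are $O(\alpha^2R^{-3/2}|D_\eta u|)$, and $\alpha^2\le\eta/\xi$. All other terms are $O(R^{-3/2}|D_\xi u|+R^{-5/2}|K|)$. To see this, use \eqref{eq:V}, \eqref{b3}, and the bounds $|Z_\xi|\les1/R$, $|J|\les R$, $|J_\xi|\les1$ and $|\nabla^2W|\les1$. This proves the first part of \eqref{n3}.

It follows that $|D_\eta Y|\les(a+b)R^{-2}$. We have $Y=0$ on $\eta=1$ and $Y=O(R^{-1/2})$ on $\Sigma_0$. Moreover,
\[
\int\frac{a+b}{R'^2}\,d\eta'\les\xi^{-1}\varrho^{\eps-1/2}\int\frac{d\eta'}{R'^2}+\frac1{R\xi}\int\bfb\,\frac{d\varrho'}{\varrho'}\les\alpha R^{-3/2}.
\]
So $|Y|\les\alpha R^{-3/2}$, and \eqref{DDu} completes the proof.
\end{proof}

The following three functions measure the difference between $g$ and the Minkowski metric in the wave equation:
\[
c_1=\frac{r_\xi}r-\frac1{2R},\qquad c_2=\frac{r_\eta}r+\frac1{2R},\qquad c_3=\frac{\Omega^2}{r^2}-\frac1{R^2}.
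\]

\begin{lemma}\label{l:coef}
$c_1=O_1\big(\varrho^{2\eps}(\eta/\xi)^{3/4}R^{-1}\big)$, $c_2=O_1(\varrho^{2\eps}R^{-1})$ and $c_3=O_1(\varrho^{2\eps}R^{-2})$.
\end{lemma}

\begin{proof}
By \eqref{n2},
\[
\ptl_\xi(2Rr_\xi-r)=2Rr_{\xi\xi}=O(\varrho^{2\eps}\eta/\xi),\qquad\ptl_\xi r_T=O(\xi^{-2}\varrho^{2\eps-1}).
\]
The functions $2Rr_\xi-r$ and $r_T$ vanish on $\Gamma$. On $\Sigma_0$ they are $O(R^2)$ and $O(R)$ respectively. Integrating along outgoing rays, where $d\varrho=\xi^{-2}d\xi$, gives
\[
|2Rr_\xi-r|\les\varrho^{2\eps}\eta\log\frac\xi\eta\les\varrho^{2\eps}R\Big(\frac\eta\xi\Big)^{3/4},\qquad|r_T|\les\varrho^{2\eps}.
\]
Now use $\beta=O_1(\varrho^{2\eps})$ and the identities
\[
c_1=\frac{2Rr_\xi-r}{2Rr},\quad c_2=\frac{r_T}r-c_1,\quad1+R^2c_3=e^{2\beta}(1+2Rc_1)(1-2Rc_2).\qedhere
\]
\end{proof}

We now fix the gauge. First make $A_\xi=0$ by a smooth change of gauge. Then $\ptl_\xi A_\eta=\Omega^2Jr^{-3}=O(\alpha R^{-2})$, so $A_\eta$ has a continuous limit as $\xi\to\infty$. We remove this limit by a change of gauge that is a $C^1$ function of $\eta$ alone. Farther out on the same outgoing ray we have $\alpha'\le\alpha(R'/R)^\eps$. Integration from infinity therefore gives
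\begin{equation}\label{A}
A_\xi=0,\qquad A_\eta=O_1(\alpha/R).
\end{equation}

Use global normal coordinates $\phi=\exp_p^{-1}u$ on $N$. Both $\phi$ and $\phi_\xi$ are $C^1$ up to the axis. In these coordinates $K=\Lambda\phi$, where $\Lambda$ is skew and the eigenvalues of $-\Lambda^2$ are squares of integers. Let $\Ch$ denote the Christoffel symbols of $h$ at $\phi$. They vanish at the origin, so \eqref{n1} gives
\begin{equation}\label{Ch}
\Ch=O_1\big((\eta/\xi)^{1/2}\big).
\end{equation}
We have
\[
D_\xi u=\phi_\xi,\qquad D_\eta u=\phi_\eta-A_\eta\Lambda\phi,\qquad\nabla W=-\Lambda^2\phi-\Ch(\Lambda\phi,\Lambda\phi).
\]
The second equation of \eqref{eq:V} now reads
\begin{equation}\label{wave}
\mathcal L\phi:=\phi_{TT}-\phi_{RR}-\frac1R\phi_R-\frac{\Lambda^2}{R^2}\phi=F,
\end{equation}
where
\begin{equation}\label{F}
\begin{aligned}
F={}&-2c_1D_\eta u-4\Ch(\phi_\xi,D_\eta u)-2c_2\phi_\xi+c_3\Lambda^2\phi\\
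&+\frac{\Omega^2}{r^2}\Ch(\Lambda\phi,\Lambda\phi)+A_\eta\Big(4\Lambda\phi_\xi+\frac{\Lambda\phi}R\Big)+\frac{2\Omega^2J}{r^3}\Lambda\phi .
\end{aligned}
\end{equation}

\subsection{Inhomogeneous Wave Equation Estimate}

Define the weights
\[
w=\xi^{-3/2}\eta^{-1/2},\qquad \hat w=\frac{\varrho^\eps}R\Big(\frac\xi\eta\Big)^{1/4}w.
\]

\begin{lemma}\label{l:lin}
Let $\varphi\in C^1(\DD)$ vanish near $\BB$, with $\Lambda\varphi=0$ on $\Gamma$. Suppose that $\mathcal L\varphi=f$ for $R>0$, where $f$ and $f_\xi$ are continuous. Suppose also that $f=O_1(\MM(\eta)\hat w)$ for a locally bounded function $\MM$. Then
\[
|\varphi_\xi|\les w\int_1^\eta\Big(\frac1{\eta'}-\frac1\eta\Big)^{\eps-1}\MM(\eta')\,\frac{d\eta'}{\eta'^2}.
\]
\end{lemma}

\begin{proof}
Extend $\varphi$ and $f$ by zero to the past, and consider a component on which $-\Lambda^2=k^2$. Then $\varphi\cos k\theta$ is locally Lipschitz in the past set $\{\eta<\eta_*\}$ of $\mathbb R^{2+1}$. It solves the wave equation with source $f\cos k\theta$ in the sense of distributions, since the axis has codimension two. So it is given by Poisson's formula.

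For a source point $(\xi',\eta',\theta)$, put
\[
x=\xi-\eta',\qquad y=\eta-\eta',\qquad s=\xi'-\eta'=2R'.
\]
The square of its Lorentzian distance to $(\xi,\eta,0)$ is linear in $s$:
\[
y(x-s)-(x-y)s\sin^2\tfrac\theta2=xy\Big(1-\frac s\sigma\Big),\qquad\sigma=\frac{xy}{y\cos^2\frac\theta2+x\sin^2\frac\theta2}.
\]
Consequently
\begin{gather*}
\varphi(\xi,\eta)=\frac1{8\pi}\int_1^\eta\!\!\int_{-\pi}^\pi\frac{\cos k\theta}{\sqrt{xy}}\,H(\eta',\sigma)\,d\theta\,d\eta',\\
H(\eta',\sigma)=\sigma^2\int_0^1\frac{\lambda\,f(\eta'+\lambda\sigma,\eta')}{\sqrt{1-\lambda}}\,d\lambda .
\end{gather*}
At the source point, $s\hat w=2s^\eps(\eta'+s)^{-5/4-\eps}\eta'^{-3/4-\eps}$. Hence
\begin{align*}
|H|+\sigma|\ptl_\sigma H|&\les\MM(\eta')\int_0^\sigma\Big(1-\frac s\sigma\Big)^{-1/2}s\hat w\,ds\\
&\les\MM(\eta')\,\eta'^{-1-\eps}\min(1,\sigma/\eta')^{1+\eps}.
\end{align*}
The function $\sigma$ satisfies
\[
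\sigma\le x,\qquad0\le\ptl_x\sigma\le\frac\sigma x,\qquad\int_{-\pi}^\pi\sigma\,d\theta=2\pi\sqrt{xy}.
\]
Differentiating under the integral sign, we therefore obtain
\[
|\varphi_\xi|\les\int_1^\eta\MM(\eta')\,\eta'^{-1-\eps}\,Q\,d\eta',\qquad Q=x^{-3/2}y^{-1/2}\min\Big(1,\frac{x^\eps\sqrt{xy}}{\eta'^{1+\eps}}\Big).
\]
If $x\ge\xi/2$, then $Q\les w(\eta/y)^{1/2}$. If $x\le\xi/2$, then $\xi\approx\eta\approx\eta'$ and $Q\les w(\eta/x)^{1-\eps}$. In both cases $Q\les w(\eta/y)^{1-\eps}$. This proves the lemma, since
\[
\eta'^{-1-\eps}(\eta/y)^{1-\eps}=\eta'^{-2}(1/\eta'-1/\eta)^{\eps-1}.\qedhere
\]
\end{proof}

\subsection{Pointwise Decay}

\begin{theorem}\label{t:point}
In $\DD$ we have $|\ptl u|_*\les w$, $|\phi|\les(\xi\eta)^{-1/2}$ and $|F|\les \hat w$.
\end{theorem}

\begin{proof}
For $\eta<\eta_*$ let
\[
\MM(\eta)=1+\sup\big\{|\phi_\xi|/w\text{ at points of $\DD$ with }\eta'\le\eta\big\}.
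\]
This is finite, by \eqref{n1} for large $\xi$ and by continuity elsewhere. We show that every term of $F$ is bounded linearly in $\MM=\MM(\eta)$.

By \eqref{n1}, $\phi\to0$ as $\xi\to\infty$. Integration from infinity gives $|\phi|\les\MM(\xi\eta)^{-1/2}$. For $\xi\ge2\eta$ this implies $|\Lambda\phi|\les\MM Rw$. For $\xi\le2\eta$ the same bound follows by integrating from $\Gamma$ or $\Sigma_0$. Thus $\Lambda\phi=O_1(\MM Rw)$.

By \eqref{eq:V} and \eqref{b3},
\[
|D_\xi\Vb|\les\MM R^{-1/2}w\approx\MM\eta^{-1}\varrho^{-1/2}\ptl_\xi\varrho.
\]
Integration along the outgoing ray gives $|\Vb|\les\MM\eta^{-1}\varrho^{1/2}$. Together with $R|\Ch||\phi_\xi|\les1$, these two bounds give $D_\eta u=O_1(\MM w\,\xi/\eta)$. In particular $|\ptl u|_*\les\MM w$.

Now integrate the first inequality of \eqref{n3} from $\BB$. Since $\MM$ is nondecreasing and
\[
\int_1^\eta(\xi-\eta')^{-3/2}\eta'^{-1/2}d\eta'\les(R\eta)^{-1/2},
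\]
we get $|Y|\les\MM R^{-1/2}w$. By \eqref{DDu}, $\phi_\xi=O_1(\MM w)$.

Lemma \ref{l:null} also gives bounds that do not involve $\MM$:
\[
\phi_\xi=O_1(\alpha/R),\qquad\Lambda\phi=O_1(\alpha),\qquad J=O_1(\alpha R),\qquad\Omega=O_1(1).
\]
We insert all these bounds into \eqref{F}, together with Lemma \ref{l:coef}, \eqref{A} and \eqref{Ch}. The first term is $O_1(\MM \hat w)$. The second is
\[
O_1\Big(\Big(\frac\eta\xi\Big)^{1/2}\cdot\frac\alpha R\cdot\frac\xi\eta\MM w\Big)=O_1\Big(\frac{\varrho^\eps}R\MM w\Big).
\]
Each remaining term is a coefficient $O_1(\varrho^\eps/R)$ multiplied by $\phi_\xi$ or by $\Lambda\phi/R$. Hence $F=O_1(\MM \hat w)$.

Apply Lemma \ref{l:lin} to $\zeta(T)\phi$, where $\zeta$ vanishes near $T_0$ and equals $1$ from some fixed time $T_1<\eta_*$ onwards. The additional source $2\zeta'\phi_T+\zeta''\phi$ is $O_1(1)$. It is supported in a fixed compact subset of $\DD$, on which $\hat w\gtrsim1$. In the variable $s=-1/\eta\in[-1,0)$, we obtain
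\[
\MM(s)\le C+C\int_{-1}^s(s-s')^{\eps-1}\MM(s')\,ds'.
\]
Here we used that the right side is nondecreasing in $s$. Choose $s_0$ with $Cs_0^\eps/\eps\le\frac12$. The part $s-s'\le s_0$ of the integral can be absorbed on the left. Gronwall's inequality on an interval of length at most $1$ then gives $\MM\les1$.
\end{proof}

\begin{lemma}\label{l:metric}
Let $\psi=R^{1/2}\phi$. For $\xi\ge2\eta$ we have
\begin{equation}\label{psi}
|\psi_{\xi\eta}|\les\xi^{-7/4}\eta^{-3/4},\qquad|\psi_\xi|\les\xi^{-7/4}\eta^{1/4}.
\end{equation}
Throughout $\DD$,
\begin{gather*}
|J|\les\frac{R^3}{\xi^3\eta},\qquad|A_\eta|\les\frac1{\xi^2\eta},\qquad\beta\les\varrho^2,\qquad|Z_\xi|\les\frac1{\xi^2},\qquad|Z_\eta|\les\frac1{\eta^2},\\
|r_T|\les\varrho,\qquad\Big|r_\xi-\frac12\Big|\les\frac\eta{\xi^2},\qquad|Z|+\Big|\frac rR-1\Big|\les\frac1\eta .
\end{gather*}
\end{lemma}

\begin{proof}
By \eqref{wave}, $4\psi_{\xi\eta}=R^{1/2}F+(\Lambda^2+\frac14)R^{-2}\psi$. Theorem \ref{t:point} and integration from $\BB$ give \eqref{psi}.

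For $\xi\le2\eta$ we integrate $|J_\xi|\les R^2w^2$. For $\xi\ge2\eta$ we use that $K$ is orthogonal to the radial vector $\phi$. This gives
\[
J_\xi=-rR^{-1/2}\ip K{\psi_\xi}=O(\xi^{-7/4}\eta^{-1/4}).
\]
The bounds for $J$ and $A_\eta$ follow.

It follows that $a\les R^{1/2}w$ and $b\les R^{1/2}w\,\xi/\eta$. So $\beta_\xi\approx a^2\les\varrho\,\xi^{-2}$, which gives $\beta\les\varrho^2$. Also $|Z_{\xi\eta}|\les(\xi\eta)^{-2}$. We integrate this from $\BB$ to bound $Z_\xi$. We then integrate it along outgoing rays to bound $Z_\eta$, using $Z_\eta=Z_\xi$ on $\Gamma$.

By \eqref{eq:r}, $|r_{\xi\xi}|+|r_{\xi\eta}|\les\xi^{-2}$. This gives the bounds for $r_T$ and $r_\xi$, and then the bound for $r/R$. The bound for $Z$ follows from $\Omega^2=4e^{2\beta}r_\xi(r_\xi-r_T)$.
\end{proof}

\subsection{Global Regularity and Completeness}

Let $\NN=\Omega^{-1}(\ptl_T-A(\ptl_T)\ptl_\theta)$ be the future unit normal of the level sets of $T$. It is a smooth, gauge independent vector field. We measure tensors over $\DD$ with the Riemannian metric $g+2\NN^\flat\otimes\NN^\flat$.

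Up to sign, the nonzero frame components of $\nabla\NN$ are $\Omega^{-1}Z_T$, $\Omega^{-1}Z_R$, $\Omega^{-1}r_T/r$ and $J/r^2$. Theorem \ref{t:point} and Lemma \ref{l:metric} therefore give
\begin{equation}\label{lip}
|dU|+|\nabla\NN|\les1.
\end{equation}

\begin{proposition}
$\eta_*=\infty$.
\end{proposition}

\begin{proof}
Suppose not. Then the future part of $\Gamma$ has finite length. For a small $\ell>0$, consider the region
\[
\mathcal U=\{\eta_*-\ell\le T\le\eta_*+\ell/4,\ \ \eta<\eta_*,\ \ \xi\le\eta_*+\ell\}.
\]
Its initial slice is a compact disc, and its lateral boundaries are null future boundaries. By \eqref{b1}, its $T$-slices are uniformly bi-Lipschitz to Euclidean discs or annuli. These have inner radius at most $\ell/4$ and outer radius between $3\ell/4$ and $2\ell$, so their Sobolev constants are uniform.

In three dimensions the curvature of $g$ is determined by its Ricci tensor, so it is quadratic in $dU$. Commuting derivatives shows that $\square_g\nabla^jU$ is a sum of terms
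\[
\nabla^{j_1}U*\dots*\nabla^{j_l}U,\qquad l\ge3,\quad j_i\ge1,\quad j_1+\dots+j_l=j+2.
\]
The coefficients are bounded, because $U$ has relatively compact image.

Suppose that $\nabla^iU$ is bounded in $L^2$ on the slices for $1\le i\le j$. By \eqref{lip}, this holds for $j=1$. Then the derivatives of order less than $j$ are bounded in every $L^q$ with $q<\infty$. A factor of order $j$ occurs only together with two first order factors. So $\square_g\nabla^jU$ is bounded in $L^2$. By \eqref{lip}, the energy inequality with multiplier $\NN$ now bounds $\nabla^{j+1}U$ in $L^2$. By induction and Sobolev embedding, all covariant derivatives of $U$ and of the curvature of $g$ are bounded in $\mathcal U$.

Consider the geodesics orthogonal to $\Gamma$ at a point close to its future end. They project to outward spacelike curves, along which $\eta$ decreases. By \eqref{lip}, parallel frames along them stay bounded, and they stay in $\mathcal U$, for a length independent of the point. So they sweep out a spacelike disc of fixed radius.

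By the Jacobi equation and its derivatives, the Cauchy data on these discs are uniformly nondegenerate and uniformly bounded in every $C^j$, in normal coordinates. Local existence and uniqueness continue $\Gamma$ for a fixed proper time beyond the centre of each disc. This contradicts the definition of $\eta_*$.
\end{proof}

\begin{lemma}\label{l:curves}
Let $\gamma:[0,s_1)\to M$, with $s_1<\infty$, be a future directed causal curve in the future of $\Sigma_0$. Suppose that it is a geodesic where $\eta\le1$, and that $|\nabla_{\dot\gamma}\dot\gamma|\le C(1+|\dot\gamma|)$ where $\eta\ge1$. Then $(\gamma,\dot\gamma)$ stays in a compact subset of $TM$.
\end{lemma}

\begin{proof}
Suppose first that $\gamma$ stays in $\eta\le1$. There the metric is \eqref{cone} and $r$ is bounded below. Conservation of energy and angular momentum bounds $\dot t$, and hence $\dot r$ and $\dot\theta$.

Otherwise we may assume that $\eta\ge1$ on $\gamma$. Let $X=\Omega\NN$ and $E=-g(\dot\gamma,X)=\Omega^2\dot T\approx|\dot\gamma|$. Put $v=r(d\theta+A)(\dot\gamma)$. Since $\gamma$ is causal, $\dot\xi,\dot\eta\ge0$ and $v^2\le\Omega^2\dot\xi\dot\eta$. Computing the Lie derivative of \eqref{metric} along $X$, we find
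\[
\dot E=Z_T\Omega^2\dot\xi\dot\eta-\frac{r_T}rv^2-rv\,dA(\ptl_T,\dot\gamma)-g(\nabla_{\dot\gamma}\dot\gamma,X).
\]
By Lemma \ref{l:metric}, $|Z_T|+|r_T|/r\les\eta^{-2}$ and $|J|/r^2\les T^{-2}$. Therefore
\[
\frac d{ds}\log(1+E)\les\frac{\dot\eta}{\eta^2}+\frac{\dot T}{T^2}+C.
\]
So $E$ and $T$ are bounded on $[0,s_1)$. Since $\eta_*=\infty$, the part of $\DD$ with $T\le\mathrm{const}$ is compact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:reg} and Corollary \ref{c:lift}]
Lemma \ref{l:curves} gives future completeness of $g$. Time reversal preserves admissibility, so $g$ is also past complete.

Consider next a causal geodesic of \eqref{lift}, with mass $m\ge0$ and conserved momenta $e_i$. Change its parameter by the factor $\det G$, which is comparable to $1$ because $U$ is bounded. Its projection $\gamma$ is then a causal curve for $g$, subject to the Lorentz force of $e_i\,dB^i$ and to the potential
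\[
\tfrac12(\det G)^{-1}(m^2+G^{ij}e_ie_j).
\]
Both forces are $O(|dU|(1+|\dot\gamma|))$. By \eqref{lip}, Lemma \ref{l:curves} applies. The conserved momenta then bound $\dot z^i$ on finite parameter intervals, so the geodesic is complete.

Finally, inextendible causal curves of \eqref{lift} project to inextendible causal curves of $g$. Hence the preimage of $\Sigma_0$ is a Cauchy surface.
\end{proof}

\subsection{Scattering for Large Data}

\begin{proof}[Proof of Theorem \ref{t:scat}]
Part (1) is contained in Theorem \ref{t:point} and Lemma \ref{l:metric}.

For (2), note that $\Phi=e^{\theta\Lambda}\phi$ is locally Lipschitz and vanishes for $\eta\le1$. By \eqref{wave}, $(\ptl_T^2-\Delta)\Phi=e^{\theta\Lambda}F$. Since $|F|\les \hat w$,
\[
\|F(T)\|_{L^2(R\,dR)}^2\les\int_0^{T-1}\varrho^{2\eps}\,\xi^{-5/2}\eta^{-3/2}\,\frac{dR}R\les T^{-7/2}.
\]
The norm of the source in $L^1([T,\infty);L^2)$ is therefore $O(T^{-3/4})$. Duhamel's formula and the energy inequality give $\Phi_\infty$ and the stated rate.

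For (3), \eqref{psi} shows that $\psi$ and $\psi_\eta$ converge as $\xi\to\infty$, locally uniformly in $\eta$. In this limit $r_\xi\to\frac12$, $r/R\to1$ and $P\to0$, by Lemma \ref{l:metric}. Hence $\FF$ is $C^1$ and $\Vb\to\FF'$. The functions $\beta$, $J$ and $-2r_\eta$ also converge. Call their limits $\beta_+$, $J_+$ and $\nu$, and note that $\nu\approx1$.

Along a curve of constant $r$, in the limit, $d\xi=\nu\,d\eta$ and $\Omega^2=\nu e^{2\beta_+}$. So proper time at null infinity is given by $d\tau=\nu e^{\beta_+}d\eta$. Passing to the limit in the $\eta$-equations of \eqref{eq:beta} and \eqref{eq:J} gives $\beta_+'=-|\FF'|^2/\nu$ and $J_+'=\ip{\Lambda\FF}{\FF'}$. Equivalently,
\[
\ptl_\tau e^{-\beta_+}=|\ptl_\tau\FF|^2,\qquad\ptl_\tau J_+=\ip{\Lambda\FF}{\ptl_\tau\FF}.
\]
At $\eta=1$ we have $\beta_+=\beta_\infty$ and $J_+=J_\infty$. By part (1), both tend to $0$ as $\eta\to\infty$. Integration gives the two identities in (3).

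The statements for the past follow by time reversal.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AGS} L. Andersson, N. Gudapati and J. Szeftel, \emph{Global regularity for the 2+1 dimensional equivariant Einstein-wave map system}, Ann. PDE 3 (2017); arXiv:1501.00616.

\bibitem{BCM} B. K. Berger, P. T. Chru\'sciel and V. Moncrief, \emph{On ``asymptotically flat'' space-times with $G_2$-invariant Cauchy surfaces}, Ann. Physics 237 (1995).

\bibitem{BKL} J. Bi\v c\'ak, J. Katz and D. Lynden-Bell, \emph{Gravitational waves and dragging effects}, arXiv:0807.3072.

\bibitem{BMG} P. Breitenlohner, D. Maison and G. Gibbons, \emph{4-dimensional black holes from Kaluza-Klein theories}, Comm. Math. Phys. 120 (1988).

\bibitem{CBG} Y. Choquet-Bruhat and R. Geroch, \emph{Global aspects of the Cauchy problem in general relativity}, Comm. Math. Phys. 14 (1969).

\bibitem{CTZ1} D. Christodoulou and A. S. Tahvildar-Zadeh, \emph{On the regularity of spherically symmetric wave maps}, Comm. Pure Appl. Math. 46 (1993).

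\bibitem{CTZ2} D. Christodoulou and A. S. Tahvildar-Zadeh, \emph{On the asymptotic behavior of spherically symmetric wave maps}, Duke Math. J. 71 (1993).

\bibitem{Ci} S. Cicortas, \emph{Weak cosmic censorship for the circularly symmetric Einstein-scalar field system in 2+1 dimensions}, arXiv:2605.19143.

\bibitem{Daf} M. Dafermos, \emph{Spherically symmetric spacetimes with a trapped surface}, Classical Quantum Gravity 22 (2005).

\bibitem{DJH} S. Deser, R. Jackiw and G. 't Hooft, \emph{Three-dimensional Einstein gravity: dynamics of flat space}, Ann. Physics 152 (1984).

\bibitem{DG} B. Dodson and N. Gudapati, \emph{On scattering for small data of 2+1 dimensional equivariant Einstein-wave map system}, arXiv:1511.09371.

\bibitem{GLS} G. J. Galloway, E. Ling and J. Sbierski, \emph{Timelike completeness as an obstruction to $C^0$-extensions}, Comm. Math. Phys. 359 (2018).

\bibitem{GH} M. Giaquinta and S. Hildebrandt, \emph{A priori estimates for harmonic mappings}, J. Reine Angew. Math. 336 (1982).

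\bibitem{diss} N. Gudapati, \emph{On the Cauchy problem for energy critical self-gravitating wave maps}, dissertation; arXiv:1311.4495.

\bibitem{G22} N. Gudapati, \emph{Scattering for the equivariant U(1) problem}, arXiv:2204.01157.

\bibitem{Hu} C. Huneau, \emph{Stability of Minkowski space-time with a translation space-like Killing field}, Ann. PDE 4 (2018); arXiv:1511.07002.

\bibitem{JG} J. Ja\l mu\.zna and C. Gundlach, \emph{Critical collapse of a rotating scalar field in 2+1 dimensions}, arXiv:1702.04601.

\bibitem{KS} J. Krieger and W. Schlag, \emph{Concentration compactness for critical wave maps}, EMS Monographs in Mathematics, 2012.

\bibitem{Mai} D. Maison, \emph{Ehlers-Harrison-type transformations for Jordan's extended theory of gravitation}, Gen. Relativity Gravitation 10 (1979).

\bibitem{Mon} V. Moncrief, \emph{Reduction of Einstein's equations for vacuum space-times with spacelike U(1) isometry groups}, Ann. Physics 167 (1986).

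\bibitem{STZ} J. Shatah and A. S. Tahvildar-Zadeh, \emph{Regularity of harmonic maps from the Minkowski space into rotationally symmetric manifolds}, Comm. Pure Appl. Math. 45 (1992).

\bibitem{ST} J. Sterbenz and D. Tataru, \emph{Regularity of wave-maps in dimension 2+1}, Comm. Math. Phys. 298 (2010).

\bibitem{St1} M. Struwe, \emph{Equivariant wave maps in two space dimensions}, Comm. Pure Appl. Math. 56 (2003).

\bibitem{St2} M. Struwe, \emph{Radially symmetric wave maps from (1+2)-dimensional Minkowski space to general targets}, Calc. Var. Partial Differential Equations 16 (2003).

\bibitem{Zh} Y. Zhou, \emph{1+2 dimensional radially symmetric wave maps revisit}, arXiv:2302.09954.

\end{thebibliography}

\end{document}
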